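\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Qbar}{\overline{\BQ}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\spe}{sp}
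\DeclareMathOperator{\divi}{div}

\begin{document}

\title[Cycles on abelian fourfolds]
{Torsion cycles and higher Chow cycles on abelian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Chow group of 1-cycles on a very general complex abelian fourfold has infinitely many elements of order $n$ for every $n\geq 2$. The algebraically trivial torsion classes form a countably infinite direct sum of copies of $\BQ/\BZ$. No such example exists in smaller dimension, and the earlier examples among abelian varieties are isogenous to products.

We also prove that the higher Chow groups $\CH^3(A,1)$ and $\CH^4(A,1)$ of a very general abelian fourfold $A$ have infinite rank modulo decomposable classes. Both results are obtained by smoothing a cycle of four curves on the product of a genus 3 Jacobian and an elliptic curve.
\end{abstract}

\maketitle
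\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Torsion cycles}
Let $X$ be a nonsingular projective complex variety, and let
$$\CH^c(X)[n]\subset \CH^c(X)$$
be the group of codimension $c$ cycle classes annihilated by an integer $n\geq 2$. The group is finite for $c=1$, for $c=\dim X$ by Roitman \cite{Roi}, and for $c=2$ by Merkurjev and Suslin \cite{MS}. The first case not covered by these results is that of 1-cycles on a fourfold.

Schoen \cite{Sch1,Sch2} discovered that finiteness can fail in that case. After work of Rosenschon and Srinivas \cite{RS}, Totaro \cite{Tot} proved that
$$\CH^3(B\times E)[n]$$
is infinite for all $n\geq 2$ when $B$ is a very general abelian threefold and $E$ is a very general elliptic curve. The torsion classes are exterior products of curves on $B$ with torsion divisors on $E$. The examples of infinite torsion in Griffiths groups found by Schreieder \cite{Schr} and Alexandrou \cite{Ale} are exterior products as well.

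A general deformation of $B\times E$ is a simple abelian variety and contains neither factor. We settle here the finiteness question for the very general abelian fourfold. For a fourfold $X$, let
$$\sT(X)\subset \CH^3(X)$$
be the subgroup of torsion classes which are algebraically equivalent to zero.

\begin{thm}\label{t1}
Let $A$ be a very general complex abelian fourfold with a polarization of any fixed type. Then
$$\sT(A)\,\cong\, \bigoplus_{i=1}^{\infty}\BQ/\BZ\,.$$
In particular, $\CH^3(A)[n]$ is infinite for every $n\geq 2$.
\end{thm}

The $n$-torsion of an intermediate Jacobian is finite, so the Abel-Jacobi map has infinite kernel on $\CH^3(A)[n]$. To our knowledge, no simple abelian variety with infinite $n$-torsion in a Chow group was previously known.

Let $\CA_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. Theorem \ref{t1} is deduced from the case $Y=\CA_4$ of the following result.

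\begin{thm}\label{t2}
Let $Y\subset \CA_4$ be an irreducible closed subvariety which strictly contains the product locus $\CA_3\times\CA_1$. The conclusion of Theorem \ref{t1} holds for the very general member of $Y$.
\end{thm}

For example, Theorem \ref{t2} applies to the Jacobian of a very general curve of genus 4.

\subsection{Higher Chow cycles}
Let $\CH^c(X,1)$ be Bloch's higher Chow group \cite{Blo1}. The classes in the image of the product
$$\CH^{c-1}(X)\otimes \BC^*\rightarrow \CH^c(X,1)$$
are {\em decomposable}, and the cokernel is denoted by $\CH^c(X,1)_{\ind}$.

Indecomposable classes were constructed by Collino \cite{Col} on hyperelliptic Jacobians, by Collino and Fakhruddin \cite{CF} on Jacobians of more general curves, and by Chen and Lewis \cite{CL} on abelian surfaces. Dimension 4 is the first in which the very general abelian variety is not isogenous to a Jacobian.

\begin{thm}\label{t3}
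Let $A$ be a very general complex abelian fourfold with a polarization of any fixed type. The vector spaces
$$\CH^3(A,1)_{\ind}\otimes\BQ \quad\text{and}\quad \CH^4(A,1)_{\ind}\otimes\BQ$$
are infinite dimensional. Each contains an infinite dimensional subspace spanned by classes with vanishing regulator in rational Deligne cohomology.
\end{thm}

\subsection{The Ceresa cycle}
Let $C$ be a very general curve of genus 3 with Jacobian $J$. The Ceresa cycle
$$[C]-[-1]_*[C]\in \CH_1(J)$$
has infinite order modulo algebraic equivalence \cite{Cer}. When placed on $J\times E$, it does not deform to the general abelian fourfold, since its Abel-Jacobi invariant is an obstruction. We show that it can nevertheless be reached from the general fourfold in two ways:
\begin{enumerate}
\item[(i)] its product with any torsion divisor class on $E$ is the specialization of a torsion cycle,
\item[(ii)] its primitive Abel-Jacobi invariant is, up to a non-zero factor, that of the residue of a higher Chow cycle.
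\end{enumerate}
The source of both is a Prym curve in $J\times E$ which consists of a copy of $C$, a copy of $-C$, and two copies of $E$. The distance in $E$ between $C$ and $-C$ remains a free parameter when the curve is smoothed. The infinitude is then inherited from the theorems of Nori \cite{Nor} and Totaro \cite{Tot} on abelian threefolds.

Prym curves were used by Fakhruddin \cite{Fak} to prove the infinite generation of Griffiths groups of the generic abelian fivefold, and by Qui\~nones Estrella \cite{Qui} to find a non-zero element of a higher Griffiths group of a generic abelian fourfold. The surface of Prym curves in a general principally polarized fourfold is described by Donagi \cite{Don}. The idea of detecting indecomposable classes by their residues on a special fiber is taken from Mildenhall \cite{Mil}, Spiess \cite{Spi}, and Sreekantan \cite{Sre}. For other recent results on the cycles of very general abelian varieties, see \cite{EGFS,Voi}.

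We do not decide whether the Griffiths group of a very general abelian fourfold is non-zero. Our constructions use the positive dimensional fibers of the Prym map and do not apply to very general abelian varieties of dimension at least 5.

\subsection{Plan of the paper}
Section \ref{s1} contains the required facts about specialization, Abel-Jacobi invariants, and genus 3 curves. The Prym curves are constructed and smoothed in Section \ref{s2}. Theorems \ref{t1} and \ref{t2} are proven in Section \ref{s3}, and Theorem \ref{t3} in Section \ref{s4}.

\section{Cycles on abelian varieties}\label{s1}

\subsection{Overview}
We set up the comparison between a very general abelian fourfold and a product $B\times E$. The results of Section \ref{s1} are known or are direct consequences of known results. Chow groups have integer coefficients unless a subscript $\BQ$ appears.

The following fact about an abelian torsion group $M$ and a prime $\ell$ will be used several times:
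\begin{itemize}
\item[$(*)$] {\em If $M[\ell]$ is finite, then every subquotient of $M$ annihilated by a power of $\ell$ is finite.}
\end{itemize}
Indeed, the $\ell$-primary part of $M$ then embeds in $(\BQ_\ell/\BZ_\ell)^r$ for some $r$.

\subsection{Specialization and residue}\label{spres}
A {\em pointed family} is a principally polarized abelian scheme
$$\CX\rightarrow S$$
of relative dimension 4 over a nonsingular connected complex curve with a point $0\in S$, whose geometric generic fiber is simple. We write $K=\BC(S)$, $\Xbar=\CX_{\Kbar}$, and $X_0$ for the fiber over $0$. Fix an extension
$$v:\Kbar^*\rightarrow\BQ$$
of the order of vanishing at $0$. There are {\em specialization} and {\em residue} homomorphisms
$$\spe:\CH^c(\Xbar)\rightarrow \CH^c(X_0)\,,\qquad
\partial:\CH^{c+1}(\Xbar,1)\rightarrow \CH^c(X_0)_{\BQ}\,.$$
The first is defined in \cite[Section 20.3]{Ful}. On classes defined over a finite extension of $K$ in which $v$ has ramification index $e$, the second is $1/e$ times the boundary map of the localization sequence \cite{Blo2}. Both commute with the action of correspondences between abelian schemes over $S$. With a suitable choice of sign,
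\begin{equation}\label{dec}
\partial(z\cdot a)=v(a)\,\spe(z)\qquad\text{for } z\in \CH^c(\Xbar)\,,\ a\in\Kbar^*\,.
\end{equation}

A class in $\CH^4(\Xbar,1)$ is represented by a finite sum $\sum (D_i,f_i)$, where $f_i$ is a non-zero rational function on a curve $D_i\subset\Xbar$ and $\sum\divi(f_i)=0$. Its boundary is the sum of the divisors of the $f_i$ on the closures of the $D_i$. The sum is supported on $X_0$.

By a {\em base change}, we mean a non-constant map $(S',0')\rightarrow(S,0)$ of nonsingular connected pointed curves. All extensions of a valuation to $\Kbar$ are conjugate. Hence, $\BC(S')$ embeds in $\Kbar$ over $K$ in such a way that $v$ is centered at $0'$. Base change therefore leaves $\Xbar$, $X_0$, and $\spe$ unchanged and only rescales $\partial$.

\subsection{Abel-Jacobi invariants}
Let $(X,\Theta)$ be a principally polarized complex abelian variety of dimension $g\geq 3$. Identify $H_k(X,\BQ)$ with $\wedge^kH_1(X,\BQ)$, and let $\theta^\vee\in H_2(X,\BQ)$ be the class of $\Theta^{g-1}/(g-1)!$. The quotient
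$$V=H_3(X,\BQ)\,/\,\theta^\vee\wedge H_1(X,\BQ)$$
is a Hodge structure of weight $-3$ and an absolutely irreducible representation of $\Sp_{2g}$. Let $V_\BZ$ be the image of $H_3(X,\BZ)$, and let
$$\sJ(X)=V_\BC\,/\,(F^{-1}V_\BC+V_\BZ)$$
be the primitive intermediate Jacobian. For every 1-cycle $z$, the cycle $z-[-1]_*z$ is homologically trivial. Its Abel-Jacobi invariant in $\sJ(X)$ defines a homomorphism
$$\nu_X:\CH_1(X)_\BQ\rightarrow \sJ(X)\otimes\BQ\,.$$
The functoriality of the Abel-Jacobi map gives:
\begin{enumerate}
\item[(a)] $\nu_X([N]_*z)=N^3\,\nu_X(z)$ for all $N\in\BZ$.
\item[(b)] If the homology class of $z$ is a multiple of $\theta^\vee$, then $\nu_X(z)$ is unchanged by translating $z$.
\item[(c)] An isogeny $\phi:X\rightarrow X'$ which respects the polarizations up to a multiple induces an isomorphism $\phi^*:\sJ(X')\otimes\BQ\rightarrow\sJ(X)\otimes\BQ$, and $\nu_X\circ\phi^*=\phi^*\circ\nu_{X'}$.
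\item[(d)] If $X=B\times E$ is a polarized product with $\dim B=3$ and projection $\pi:X\rightarrow B$, then $\nu_B\circ\pi_*$ factors through $\nu_X$.
\end{enumerate}

We call $X$ {\em $\Qbar$-generic} if its moduli point lies on no proper closed subvariety of $\CA_g$ defined over $\Qbar$. The following vanishing goes back to Nori, see \cite{Pir}. We include a proof by the method of Green \cite{Gre} and Voisin.

\begin{lemma}\label{van}
If $A$ is a $\Qbar$-generic principally polarized abelian fourfold, then $\nu_A=0$.
\end{lemma}

\begin{proof}
Let $z$ be a 1-cycle on $A$, and let $\CA_4(3)$ be the fine moduli space with level 3 structure. Spread out $(A,z)$ over a $\Qbar$-variety which is smooth over $\CA_4(3)$, and cut by general hyperplanes through the given complex point. We obtain $(A,z)$ as a fiber of a family over a connected variety $U$ which is \'etale over $\CA_4(3)$.

Let $\widetilde{\nu}$ be a local holomorphic lift of the resulting normal function to the flat bundle $V\otimes\mathcal{O}_U$. By Griffiths transversality,
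$$\nabla\widetilde{\nu}\in F^{-2}\otimes\Omega^1_U\,.$$
Consider the complexes of vector bundles induced by $\nabla$,
\begin{equation}\label{kos}
\Gr_F^{j}\rightarrow \Gr_F^{j-1}\otimes\,\Omega_U^1\rightarrow \Gr_F^{j-2}\otimes\,\Omega_U^2\,.
\end{equation}
The tangent space of $U$ at a point is the nilradical $\mathfrak{n}$ of a Siegel parabolic subalgebra of $\mathfrak{sp}_8$. The sum over $j$ of the middle cohomology groups of \eqref{kos} at the point is $H^1(\mathfrak{n},V_\BC)$. Since the parabolic is maximal, Kostant's theorem \cite{Kos} shows that $H^1(\mathfrak{n},V_\BC)$ is an irreducible representation of the Levi factor $\mathfrak{gl}_4$. The grading by $j$ is given by a central element of $\mathfrak{gl}_4$, so only one value of $j$ contributes. For $j=-2$, the ranks in \eqref{kos} are $20$, $40$, and $0$. Hence, $j=-2$ contributes, and \eqref{kos} is exact for all $j\geq -1$.

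Applying the exactness successively for $j=-1,0,1$, we can correct $\widetilde{\nu}$ by a section of $F^{-1}$ to obtain $\nabla\widetilde{\nu}=0$. Since $H^0(\mathfrak{n},V_\BC)=\Gr_F^{-3}$, the bundle $F^{-1}$ has no non-zero local flat sections. The flat lift is therefore unique modulo $V_\BZ$, and its class in $V\otimes(\BC/\BQ)$ is monodromy invariant. The monodromy group has finite index in $\Sp_8(\BZ)$ and has no non-zero invariants in $V$. We conclude that $\widetilde{\nu}$ is rational.
\end{proof}

\begin{lemma}\label{vansp}
If a pointed family has a $\Qbar$-generic closed fiber, then $\nu_{X_0}\circ\spe=0$ on $\CH_1(\Xbar)$.
\end{lemma}

\begin{proof}
After base change, a 1-cycle on $\Xbar$ extends to a relative cycle on $\CX$ and defines a holomorphic section of the family of tori $\sJ(X_s)$. All but countably many fibers are $\Qbar$-generic. By Lemma \ref{van}, a fixed non-zero multiple of the section vanishes at uncountably many points, and hence everywhere.
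\end{proof}

\subsection{Genus 3 curves}\label{g3}
Let $B$ be a very general principally polarized abelian threefold. In particular, $B$ has Picard number 1 and is not isogenous to a hyperelliptic Jacobian. Let
$$\sG\subset \CH_1(B)$$
be the subgroup generated by all classes $\phi^*[C]$, where $C$ is a nonsingular genus 3 curve, embedded in its Jacobian $J$ by an Abel-Jacobi map, and
$$\phi:B\rightarrow J$$
is an isogeny. Since $-\phi$ is also an isogeny, $\sG$ contains the pull-backs of all the Ceresa cycles.

\begin{lemma}[Nori \cite{Nor}, Bardelli \cite{Bar}]\label{nori}
For $B$ outside a countable union of proper analytic subsets of moduli, $\nu_B(\sG)$ spans an infinite dimensional $\BQ$-vector space.
\end{lemma}

\begin{proof}
We recall Nori's argument. Let $H$ be the closure of the hyperelliptic locus in the Siegel space $\mathfrak{H}_3$. Away from $H$, the Ceresa cycle defines a two-valued normal function $\pm\mu$, which is not torsion \cite{Cer}. The Torelli map is a double cover branched along the hyperelliptic locus, so $\mu$ changes sign around a general point of each component of $H$.

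A multiple of $\gamma\in\Sp_6(\BQ)$ defines a family of isogenies from the threefold with period $\tau$ to the threefold with period $\gamma\tau$. The pull-back $\mu_\gamma$ of $\mu$ is branched exactly along $\gamma^{-1}H$. The orbits of $\Sp_6(\BQ)$ are dense, so we can choose $\gamma_1,\gamma_2,\ldots$ with
$$\gamma_r^{-1}H\not\subset\bigcup_{i<r}\gamma_i^{-1}H\,.$$
Suppose $\sum_{i\leq r} n_i\mu_{\gamma_i}=0$ on an open set for integers $n_i$ with $n_r\neq 0$. Continuation around a point of $\gamma_r^{-1}H$ outside the other divisors yields $2n_r\mu_{\gamma_r}=0$, a contradiction. Each of the countably many possible relations therefore holds only on a proper analytic subset.
\end{proof}

We fix such a threefold $B$, a countable algebraically closed field $k\subset\BC$ over which $B$ is defined, and a complex elliptic curve $E$ with $j(E)\notin k$. We will use the following two theorems.
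\begin{enumerate}
\item[(T)] (Totaro \cite{Tot}) {\em For every prime $\ell$, there is an $m\geq 1$ for which the image of $\sG$ in $\CH_1(B)/\ell^m$ is infinite.}\footnote{The main theorem of \cite{Tot} states that $\CH^2(B)/\ell$ is infinite. It is proven by showing that the pull-backs of Ceresa cycles under isogenies generate an infinite subgroup modulo a power of $\ell$. The non-divisibility rests on work of Bloch and Esnault \cite{BE}.}
\item[(S)] (Schoen \cite[Theorem 0.2]{Sch1}) {\em The exterior product
$$\CH_1(B)\otimes\Pic(E)_{\tors}\rightarrow\CH_1(B\times E)$$
is injective.}\footnote{By Lecomte's rigidity theorem \cite{Lec}, the left side is the same whether $B$ is considered over $k$ or over $\BC$.}
\end{enumerate}

\begin{lemma}\label{inf}
Let $\ell$ and $m$ be as in \textup{(T)}, and let $\lambda\in\Pic(E)$ have order $\ell^m$. The classes $z\times\lambda$ for $z\in\sG$ form an infinite subgroup of $\CH_1(B\times E)[\ell^m]$.
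\end{lemma}

\begin{proof}
Let $M$ be the torsion subgroup of $\CH_1(B)=\CH^2(B)$, and let $Q=\CH_1(B)/M$. By \cite{MS} and $(*)$, the group $M/\ell^m$ is finite. By (T), the image of $\sG$ in $Q/\ell^m$ is then infinite. Since $Q$ is torsion free, the map
$$Q/\ell^m\rightarrow Q\otimes\Pic(E)_{\tors}\,,\qquad z\mapsto z\otimes\lambda$$
is injective. Hence, there are infinitely many distinct elements $z\otimes\lambda$ with $z\in\sG$ in $\CH_1(B)\otimes\Pic(E)_{\tors}$. We conclude by (S).
\end{proof}

\subsection{Families through $B\times E$}

\begin{lemma}\label{fam}
Let $Y$ be as in Theorem \ref{t2}, and let $A$ be a very general member of $Y$. There is a pointed family with $X_0=B\times E$ which has $A$ as a closed fiber, and an isomorphism of fields $\Kbar\cong\BC$ which carries $\Xbar$ to $A$.
\end{lemma}

\begin{proof}
Let $Y'\subset\CA_4(3)$ be an irreducible component of the preimage of $Y$, defined over a countable algebraically closed field $k'\subset\BC$. Since $A$ is very general, it is given by a complex point of $Y'$ lying over the generic point of $Y'_{k'}$. Let $S$ be the normalization of an irreducible curve in $Y'$ which joins this point to a point over $[B\times E]$.

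The generic point of $S$ also lies over the generic point of $Y'_{k'}$. Hence, $A$ and $\Xbar$ are base extensions of the same abelian variety over $k'(Y')$. The fields $\BC$ and $\Kbar$ are algebraically closed of the same transcendence degree over $k'(Y')$, so they are isomorphic over $k'(Y')$. Finally, $A$ is simple, since $\dim Y\geq 8$ and the non-simple fourfolds form a countable union of subvarieties of dimension at most 7.
\end{proof}

The isomorphism of Lemma \ref{fam} identifies the Chow groups and higher Chow groups of $\Xbar$ and $A$. It respects algebraic equivalence, decomposability, and the action of $[-1]$.

\begin{lemma}\label{iso}
Let $\CX\rightarrow S$ be a pointed family with $X_0=B\times E$, and let $\phi:B\rightarrow J$ be an isogeny to a Jacobian. After base change, there is a pointed family $\CX'\rightarrow S$ with $X_0'=J\times E'$ and an isogeny
$$\Phi:\CX\rightarrow\CX'$$
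whose special fiber is $\phi\times\epsilon$ for an isogeny $\epsilon:E\rightarrow E'$.
\end{lemma}

\begin{proof}
Since $B$ has Picard number 1, $\phi$ pulls back the principal polarization of $J$ to $n$ times that of $B$ for some $n$. Choose $\epsilon$ of degree $n$. The kernel of $\phi\times\epsilon$ is a maximal isotropic subgroup of $X_0[n]$. It extends to a maximal isotropic subgroup scheme of $\CX[n]$ over an \'etale neighborhood of $0$. The quotient $\CX'$ is principally polarized.
\end{proof}

\section{Prym curves}\label{s2}

\subsection{Overview}
Let $C$ be a nonsingular non-hyperelliptic curve of genus 3 with Jacobian $J$. In Section \ref{s2}, and in Propositions \ref{ptors} and \ref{pk1} below, $E$ denotes an arbitrary elliptic curve. We construct nodal curves of genus 9 in $J\times E$ and show that they can be smoothed along every pointed family with special fiber $J\times E$.

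\subsection{A cycle of four curves}
Let $p,q\in C$ be distinct points, and let $b\in E$ be non-zero. The curve
$$(C\sqcup E)\,/\,(p\sim 0\,,\ q\sim b)$$
is stable of genus 5. It has an \'etale double cover
$$D=C_1\cup E_1\cup C_2\cup E_2\,,$$
where $C_i$ and $E_i$ are copies of $C$ and $E$, the point $p\in C_i$ is glued to $0\in E_i$, and the point $q\in C_i$ is glued to $b\in E_{3-i}$. The dual graph of $D$ is a square, on which the covering involution $\iota$ acts by a half turn. We mark two nonsingular points
$$x\in C_1\,,\qquad y\in C_2\,.$$

Let $R$ be the base of an algebraic miniversal deformation of the genus 5 curve together with its \'etale cover and the two points. The variety $R$ is nonsingular of dimension 14, and we replace it freely by \'etale neighborhoods of the base point. Let
$$\CD\rightarrow R$$
be the family of covering curves. Let $t_1$ and $t_2$ be the smoothing parameters of the nodes $p\sim 0$ and $q\sim b$, and let
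$$W=\{t_1=t_2=0\}\subset R\,.$$
The locus $W$ parameterizes the deformations of the data $(C,E,p,q,b,x,y)$. The total space $\CD$ is nonsingular.

Since $\iota$ acts trivially on the homology of the dual graph, the covers are allowable in the sense of Beauville. Their Prym varieties form a principally polarized abelian scheme
$$\CP\rightarrow R$$
of relative dimension 4, with fiber $J\times E$ over a point of $W$, see \cite[Sections 5 and 6]{Bea} and \cite[Part I]{DS}. For a nonsingular fiber $D_r$, we have
$$H_1(\CP_r,\BZ)=(1-\iota)H_1(D_r,\BZ)\,.$$
A class $\gamma\in H_1(C,\BZ)\oplus H_1(E,\BZ)$ corresponds to $(1-\iota)\gamma_1$, where $\gamma_1$ is the copy of $\gamma$ on $C_1\cup E_1$, transported to $D_r$.

On the nonsingular fibers, the Abel-Prym map is
\begin{equation}\label{ap}
\alpha(z)=\mathcal{O}(z-\iota z-x+\iota x)\in\CP_r\subset\Pic^0(D_r)\,.
\end{equation}
A rational section of an abelian scheme over a nonsingular variety is regular \cite[Section 8.4]{BLR}. Hence, \eqref{ap} extends to a morphism $\alpha:\CD\rightarrow\CP$.

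\begin{lemma}\label{limit}
Over a point of $W$, the map $\alpha:D\rightarrow J\times E$ is given by
\begin{align*}
z\in C_1&\ \mapsto\ (z-x,\,0)\,, & e\in E_1&\ \mapsto\ (p-x,\,e)\,,\\
z\in C_2&\ \mapsto\ (p+q-x-z,\,b)\,, & e\in E_2&\ \mapsto\ (q-x,\,b-e)\,.
\end{align*}
\end{lemma}

\begin{proof}
On the homology of a nonsingular fiber, $\alpha$ induces $1-\iota$. By continuity, $\alpha$ induces the standard inclusions on $H_1(C_1)$ and $H_1(E_1)$ and their negatives on $H_1(C_2)$ and $H_1(E_2)$. The restriction of $\alpha$ to each component is thus determined up to translation. The translations are fixed by $\alpha(x)=0$ and the matching at the nodes.
\end{proof}

\subsection{Periods}
Choose symplectic bases of $H_1(C,\BZ)$ and $H_1(E,\BZ)$. Near the base point, write the period matrix of $\CP$ as
\begin{equation}\label{per}
\begin{pmatrix}\tau & w\\ w^{t}&\tau'\end{pmatrix}\,,\qquad
\tau\in\mathfrak{H}_3\,,\quad \tau'\in\mathfrak{H}_1\,,\quad w\in\BC^3\,.
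\end{equation}
On $W$, we have $w=0$, and $\tau$ and $\tau'$ are the periods of $C$ and $E$. By local Torelli for non-hyperelliptic curves, $\tau$, $\tau'$, and the positions of the five points are local coordinates on $W$. After extending the positions arbitrarily to holomorphic functions on $R$, we obtain local coordinates
$$(\tau,\,\tau',\,t_1,\,t_2,\,p,\,q,\,b,\,x,\,y)$$
on $R$. Since $w$ vanishes on $W$, we can write
$$w=t_1w_1+t_2w_2$$
for holomorphic functions $w_1$ and $w_2$ with values in $\BC^3$.

For $z\in C$, let $\omega(z)\in\BC^3$ be the vector of normalized differentials evaluated in a local coordinate. The map $z\mapsto[\omega(z)]$ is the canonical embedding of $C$ as a plane quartic.

\begin{lemma}\label{fay}
On $W$, we have $w_1=c_1\,\omega(p)$ and $w_2=c_2\,\omega(q)$ for nowhere vanishing functions $c_1$ and $c_2$.
\end{lemma}

\begin{proof}
Over the divisor $t_2=0$, normalize the remaining node of the genus 5 curve. The result is a curve $C'$ of genus 4 which deforms the compact type curve $(C\sqcup E)/(p\sim 0)$ with smoothing parameter $t_1$. The double cover is the Wirtinger cover formed by two copies of $C'$, and its Prym variety is the Jacobian of $C'$. By the variational formula for a separating node \cite[Chapter III]{Fay}, \cite{Yam}, the off-diagonal block of the period matrix of $C'$ is
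$$c_1\,t_1\,\omega(p)+O(t_1^2)\,,\qquad c_1\neq 0\,.$$
The argument over $t_1=0$ is the same. There, $C_1$ is joined to $E_2$, which only changes the sign of the block.
\end{proof}

\subsection{Smoothing}
Let $\CX\rightarrow S$ be a pointed family with $X_0=J\times E$. After passing to \'etale neighborhoods in $S$ and $R$, the chosen symplectic bases define level 3 structures on $\CX$ and $\CP$. Let
$$\CY=S\times_{\CA_4(3)}R\,.$$
The pull-backs of $\CX$ and $\CP$ to $\CY$ agree, so $\CY$ parameterizes curves with maps $\alpha$ to the fibers of $\CX$. Let $s$ be a local coordinate on $S$ at $0$.

\begin{prop}\label{smooth}
For a suitable choice of the base point of $R$, there is a germ of a holomorphic map over $S$,
$$F:S\times(C\times E\times C\times C)\rightarrow\CY\,,\qquad (s,p,b,x,y)\mapsto F(s,p,b,x,y)\,,$$
at a point with $s=0$, which has the following properties:
\begin{enumerate}
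\item[(i)] $F(0,p,b,x,y)$ is the point of $W$ with data $(C,E,p,q(p),b,x,y)$, where $q(p)$ is a holomorphic function of $p$ alone,
\item[(ii)] $t_1t_2\neq 0$ at $F(s,p,b,x,y)$ whenever $s\neq 0$,
\item[(iii)] the map $(p,x,y)\mapsto p+q(p)-x-y\in J$ is a local isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
Write the period matrix of $X_s$ in the form \eqref{per} with entries $\tau(s)$, $\tau'(s)$, and $w(s)$. Since $\Xbar$ is simple, $w(s)$ is not identically zero. Hence,
$$w(s)=s^d\,u(s)\,,\qquad d\geq 1\,,\quad u(0)\neq 0\,.$$

A general line through $[u(0)]\in\mathbb{P}^2$ meets the quartic $C$ transversally in at least three points other than $[u(0)]$. Let $p$ and $q$ be two of them. As $p$ moves, the line through $[u(0)]$ and $p$ meets $C$ in a unique point $q(p)$ near $q$. The derivative of the Abel-Jacobi image of $p+q(p)$ is
$$\omega(p)+q'(p)\,\omega(q)\neq 0\,.$$
Choose $x,y\in C\setminus\{p,q\}$ so that $\omega(x)$ and $\omega(y)$ complete this vector to a basis of $\BC^3$. Then (iii) holds. Choose any $b\neq 0$.

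In the coordinates on $R$, we set
$$\tau=\tau(s)\,,\quad \tau'=\tau'(s)\,,\quad t_1=s^dr_1\,,\quad t_2=s^dr_2$$
with new variables $r_1$ and $r_2$. The period matrices of $\CP$ and $X_s$ then agree if
\begin{equation}\label{eq}
r_1w_1+r_2w_2=u(s)\,.
\end{equation}
By Lemma \ref{fay}, the restriction of \eqref{eq} to $s=0$ is
\begin{equation}\label{eq0}
r_1c_1\,\omega(p)+r_2c_2\,\omega(q)=u(0)\,.
\end{equation}
The points $p$, $q$, and $[u(0)]$ are distinct and collinear, so \eqref{eq0} has a solution with $r_1r_2\neq 0$ at the base point. The derivatives of the left side with respect to $r_1$, $r_2$, and $q$ span the same space as
$$\omega(p)\,,\quad\omega(q)\,,\quad\omega'(q)\,.$$
These vectors are independent, since the line is not tangent to $C$ at $q$. By the implicit function theorem, \eqref{eq} can be solved for $(r_1,r_2,q)$ in terms of $(s,p,b,x,y)$. The solution defines $F$. Equation \eqref{eq0} forces $q=q(p)$ for $s=0$, which gives (i). Property (ii) follows from $r_1r_2\neq 0$.
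\end{proof}

\section{Torsion cycles}\label{s3}

\subsection{Overview}
In Lemma \ref{limit}, only the image of $C_2$ moves with $b$. We extend the resulting 1-parameter family of cycles from $X_0$ to $\Xbar$. Torsion line bundles on the parameter curve then lift and produce torsion cycles on $\Xbar$.

\subsection{Lifting torsion classes}

\begin{prop}\label{ptors}
Let $\CX\rightarrow S$ be a pointed family with $X_0=J\times E$, where $J$ is the Jacobian of a nonsingular non-hyperelliptic genus 3 curve $C$. Then
$$[C]\times\lambda\,\in\,\spe\big(\sT(\Xbar)\big)$$
for every $\lambda\in\Pic(E)_{\tors}$.
\end{prop}

\begin{proof}
Algebraically trivial classes form a divisible group, so their exterior products with $\lambda$ vanish. Hence, $[C]\times\lambda$ does not depend on the Abel-Jacobi embedding. The group $\spe(\sT(\Xbar))$ is stable under $[-1]_*$. It therefore suffices to prove the claim for one translate $\Gamma$ of $-C$ in place of $C$.

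\vspace{6pt}
\noindent{\em Step 1.} We construct a surface in $\CY$.

In Proposition \ref{smooth}, fix $p$, $x$, and $y$ and consider the arc
$$b\mapsto F(0,p,b,x,y)\,.$$
Along the arc, the isomorphism classes of $(C,p,q,x,y)$ and $E$ are constant. These conditions define an algebraic subset of $W$ of dimension 1. The Zariski closure of the arc is therefore an irreducible curve $T$ in the fiber of $\CY$ over $0$. Let
$$\beta:T\rightarrow E$$
be the second coordinate of $\alpha(y)\in J\times E$. By Lemma \ref{limit}, $\beta=b$ on the arc, so $\beta$ is not constant. Again by Lemma \ref{limit},
\begin{equation}\label{move}
\alpha_*[D_t]=Z+\Gamma\times\{\beta(t)\}
\end{equation}
for a fixed 1-cycle $Z$ and a fixed translate $\Gamma$ of $-C$. Equation \eqref{move} holds on the arc, and hence for general $t\in T$.

The image of the germ $F$ lies in an irreducible component $\CY'$ of $\CY$, which dominates $S$ and contains $T$. In the local ring of $\CY'$ at the generic point of $T$, choose a prime ideal with 1-dimensional quotient which does not contain a uniformizer of $S$ at $0$. It defines an integral surface
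$$T\subset\CT\subset\CY$$
which dominates $S$.

\vspace{6pt}
\noindent{\em Step 2.} We associate cycles to line bundles.

Apply semistable reduction to a compactification of $\CT$ over $S$. After base change, and after replacing $\CT$ by a component of its pull-back which contains $T$, we obtain a nonsingular surface $\CT'$ with the following properties:
\begin{itemize}
\item $\CT'$ is projective over $S$ with connected fibers,
\item the fiber over $0$ is a reduced nodal curve with nonsingular components $T_0,\ldots,T_r$,
\item there is an $S$-morphism to $\CT$ from an open set $\CT^\circ\subset\CT'$ which meets $T_0$, and $T_0$ dominates $T$.
\end{itemize}
Pull back $\CD$ to $\CT^\circ$, push forward its fundamental cycle to $\CT^\circ\times_S\CX$ by $\alpha$, and take the closure. The result is a cycle $\CZ$ of codimension 3 on the nonsingular variety $\CT'\times_S\CX$. Define a homomorphism
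$$\zeta:\Pic(\CT')\rightarrow\CH^3(\CX)\,,\qquad
\zeta(L)=\mathrm{pr}_{2*}\big(\mathrm{pr}_1^*c_1(L)\cdot\CZ\big)\,.$$
If $L$ is torsion, then $L$ has degree 0 on the geometric generic fiber of $\CT'$, which is a nonsingular connected curve. Hence,
$$\zeta(L)|_{\Xbar}\in\sT(\Xbar)\,.$$

Let $\CZ_i$ be the restriction of the class of $\CZ$ to $T_i\times X_0$. The pull-back of the divisor $X_0\subset\CX$ to $\CT'\times_S\CX$ is $\sum_i T_i\times X_0$. By the projection formula,
\begin{equation}\label{res}
\spe\big(\zeta(L)|_{\Xbar}\big)=\zeta(L)|_{X_0}=\sum_{i=0}^r\CZ_{i*}\,c_1(L|_{T_i})\,.
\end{equation}
Let $\beta_0:T_0\rightarrow E$ be the finite morphism induced by $\beta$. Since $\CD$ is flat over $\CT^\circ$, the class $\CZ_{0*}[t]$ is given by \eqref{move} for general $t\in T_0$. Every divisor class on $T_0$ has a representative supported on such points. We find
\begin{equation}\label{act}
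\CZ_{0*}\,\delta=[\Gamma]\times\beta_{0*}\delta\qquad\text{for all }\delta\in\Pic^0(T_0)\,.
\end{equation}

\vspace{6pt}
\noindent{\em Step 3.} We choose the line bundle.

The map $\beta_{0*}:\Pic^0(T_0)\rightarrow\Pic^0(E)$ is a surjection of abelian varieties, and hence is surjective on torsion points. Choose $\delta$ of finite order $n$ with $\beta_{0*}\delta=\lambda$. For the nodal curve $\CT'_0=\bigcup_i T_i$, the restriction
$$H^1_{\text{\'et}}(\CT'_0,\mu_n)\rightarrow\bigoplus_{i=0}^r H^1_{\text{\'et}}(T_i,\mu_n)=\bigoplus_{i=0}^r\Pic(T_i)[n]$$
is surjective. By proper base change, a preimage of $(\delta,0,\ldots,0)$ extends to $\CT'$ after replacing $S$ by an \'etale neighborhood of $0$. We obtain an $n$-torsion line bundle $L$ on $\CT'$ which restricts to $\delta$ on $T_0$ and is trivial on the other $T_i$. By \eqref{res} and \eqref{act},
\[\spe\big(\zeta(L)|_{\Xbar}\big)=[\Gamma]\times\lambda\,.\qedhere\]
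\end{proof}

\subsection{Proof of Theorem \ref{t2}}
Let $B$ and $E$ be as in Section \ref{g3}, and let $\CX\rightarrow S$ be the family of Lemma \ref{fam}. We claim
\begin{equation}\label{all}
z\times\lambda\in\spe\big(\sT(\Xbar)\big)\qquad\text{for all } z\in\sG\,,\ \lambda\in\Pic(E)_{\tors}\,.
\end{equation}
We may assume $z=\phi^*[C]$. The curve $C$ is not hyperelliptic by the choice of $B$. Let $\Phi:\CX\rightarrow\CX'$ be as in Lemma \ref{iso}, and write $\lambda=\epsilon^*\lambda'$ with $\lambda'\in\Pic(E')_{\tors}$. By Proposition \ref{ptors}, there is a class $z'\in\sT(\Xbar{}')$ with $\spe(z')=[C]\times\lambda'$. Then $\Phi^*z'\in\sT(\Xbar)$ and
$$\spe(\Phi^*z')=(\phi\times\epsilon)^*\big([C]\times\lambda'\big)=z\times\lambda\,,$$
which proves \eqref{all}.

Let $\ell$ be a prime. By \eqref{all} and Lemma \ref{inf}, the group $\sT(A)\cong\sT(\Xbar)$ has an infinite subquotient annihilated by $\ell^m$. By $(*)$, the group $\sT(A)[\ell]$ is infinite.

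As the torsion subgroup of a divisible group, $\sT(A)$ is divisible. It is therefore a direct sum of groups $\BQ_\ell/\BZ_\ell$, and every prime occurs infinitely often. The torsion of the Chow groups is unchanged under extensions of algebraically closed fields of characteristic 0 by \cite{Lec}. Since $A$ is defined over a countable field, $\sT(A)$ is countable. We conclude
$$\sT(A)\cong\bigoplus_{\ell}\bigoplus_{i=1}^\infty\BQ_\ell/\BZ_\ell=\bigoplus_{i=1}^\infty\BQ/\BZ\,,$$
as required. \qed

\subsection{Proof of Theorem \ref{t1}}
The principally polarized case is Theorem \ref{t2} for $Y=\CA_4$. In general, there is an isogeny $\psi:A\rightarrow A'$ to a very general principally polarized fourfold. Since $\psi_*\psi^*=\deg(\psi)$ and $\sT(A')$ is divisible,
$$\psi_*:\sT(A)\rightarrow\sT(A')$$
is surjective. By $(*)$, the group $\sT(A)[\ell]$ is infinite for all $\ell$. The structure of $\sT(A)$ follows as before. \qed

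\section{Higher Chow cycles}\label{s4}

\subsection{Overview}
We now use all four parameters of Proposition \ref{smooth} to make $\alpha(y)$ a torsion point. As in Collino's construction \cite{Col}, a torsion divisor class provides a rational function and then a higher Chow cycle. The function vanishes to different orders along $C_1$ and $C_2$, so the residue detects the Ceresa cycle.

\subsection{The residue}

\begin{prop}\label{pk1}
Let $\CX\rightarrow S$ be as in Proposition \ref{ptors}, and let $\pi:J\times E\rightarrow J$ be the projection. There is a class $\xi\in\CH^4(\Xbar,1)$ with
$$\nu_J(\pi_*\partial\xi)=c\cdot\nu_J([C])\,,\qquad c\in\BQ^*\,.$$
\end{prop}

\begin{proof}
{\em Step 1.} We impose the torsion condition.

Evaluating $\alpha(y)$ along $F$ gives a germ of a holomorphic map over $S$,
$$S\times(C\times E\times C\times C)\rightarrow\CX\,.$$
By Lemma \ref{limit}, its restriction to $s=0$ is
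$$(p,b,x,y)\mapsto\big(p+q(p)-x-y,\ b\big)\,.$$
By Proposition \ref{smooth} (iii), the germ is a local isomorphism. Its image contains a torsion point of $X_0$, of order $N$ say, and hence the germ of the $N$-torsion section through that point.

Let $\CY_N\subset\CY$ be the closed subscheme defined by $N\alpha(y)=0$. By Proposition \ref{smooth} (i) and (ii), we have found a point of $\CY_N$ over $0\in S$ and over $W$ which lies in the closure of the open set
$$\{s\neq 0\,,\ t_1t_2\neq 0\}\subset\CY_N\,.$$
Choose an algebraic curve through the point which meets the open set. After base change, we obtain a family of nodal curves $\CD\rightarrow S$ with an involution $\iota$, sections $x$ and $y$, and a morphism $\alpha:\CD\rightarrow\CX$. The generic fiber $D_K$ is nonsingular, the special fiber is described by Lemma \ref{limit}, and $N\alpha(y)=0$. Let
$$a_1,a_2>0$$
be the orders of vanishing of $t_1$ and $t_2$ at $0\in S$.

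\vspace{6pt}
\noindent{\em Step 2.} We define the cycle.

By \eqref{ap}, there is a rational function $f$ on $D_K$ with
$$\divi(f)=N\,(y-\iota y-x+\iota x)\,.$$
Let $\psi=[N]\circ\alpha$. Formula \eqref{ap} also gives
$$\alpha(x)=0\,,\qquad \alpha(\iota y)-\alpha(\iota x)=-\alpha(y)\,.$$
Hence, $\psi(y)=\psi(x)$ and $\psi(\iota y)=\psi(\iota x)$, and the 0-cycle $\psi_*\divi(f)$ vanishes. The image curve $\psi(D_K)$, together with the norm of $f$, defines a class
$$\xi\in\CH^4(\Xbar,1)\,.$$

\vspace{6pt}
\noindent{\em Step 3.} We calculate the residue.

For a component $G$ of the special fiber, let $m_G$ be the order of $f$ along $G$ on the normal surface $\CD$. Up to the positive factor introduced by the base change,
$$\partial\xi=\sum_G m_G\,\psi_*[G]\,.$$
At a node with smoothing parameter $t_i$, the two branches have intersection number $1/a_i$. The divisor of $f$ on $\CD$ and the full fiber both have degree 0 on each component. The sections $x$ and $\iota y$ meet $C_1$, and the sections $y$ and $\iota x$ meet $C_2$. Taking degrees on $E_1$, $E_2$, and $C_1$, we find
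\begin{align*}
\frac{m_{C_1}-m_{E_1}}{a_1}+\frac{m_{C_2}-m_{E_1}}{a_2}&=0\,,\\
\frac{m_{C_1}-m_{E_2}}{a_2}+\frac{m_{C_2}-m_{E_2}}{a_1}&=0\,,\\
\frac{m_{E_1}-m_{C_1}}{a_1}+\frac{m_{E_2}-m_{C_1}}{a_2}&=2N\,.
\end{align*}
By the first two equations, both fractions in the third are equal to $(m_{C_2}-m_{C_1})/(a_1+a_2)$. Therefore,
$$m_{C_2}-m_{C_1}=N(a_1+a_2)\,.$$

By Lemma \ref{limit}, the map $\pi\circ\alpha$ contracts $E_1$ and $E_2$, and sends $C_1$ and $C_2$ to translates of $C$ and $-C$. The homology class of $C$ is $\theta^\vee$. Properties (a) and (b) yield
$$\nu_J\Big(\pi_*\sum_G m_G\,\psi_*[G]\Big)=N^3(m_{C_1}-m_{C_2})\,\nu_J([C])=-N^4(a_1+a_2)\,\nu_J([C])\,.$$
The coefficient is not zero.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
Pull-back and push-forward by an isogeny preserve decomposable classes and commute with $[-1]^*$. Since pull-back followed by push-forward is multiplication by the degree, we may assume $A$ is principally polarized. Let $B$ and $E$ be as in Section \ref{g3}, and let $\CX\rightarrow S$ be the family of Lemma \ref{fam} for $Y=\CA_4$. It has the $\Qbar$-generic closed fiber $A$.

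\vspace{6pt}
\noindent{\em Step 1.} We treat $\CH^4(A,1)$.

Let $\pi:B\times E\rightarrow B$ be the projection, and define
$$\rho=\nu_B\circ\pi_*\circ\partial\ :\ \CH^4(\Xbar,1)_\BQ\rightarrow\sJ(B)\otimes\BQ\,.$$
By \eqref{dec}, Lemma \ref{vansp}, and property (d), the map $\rho$ vanishes on decomposable classes.

Let $\phi^*[C]$ be a generator of $\sG$, and let $\Phi:\CX\rightarrow\CX'$ be as in Lemma \ref{iso}. Let $\xi'$ be the class given by Proposition \ref{pk1} for $\CX'$, and let $\pi':J\times E'\rightarrow J$ be the projection. Since
$$\pi_*\circ(\phi\times\epsilon)^*=\deg(\epsilon)\cdot\phi^*\circ\pi'_*\,,$$
property (c) gives
$$\rho(\Phi^*\xi')=c\,\deg(\epsilon)\cdot\nu_B(\phi^*[C])\,,\qquad c\neq 0\,.$$
The image of $\rho$ therefore contains $\nu_B(\sG)$ and is infinite dimensional by Lemma \ref{nori}.

By property (a), we have $\rho(\xi-[-1]^*\xi)=2\rho(\xi)$. Hence, there are classes
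$$\xi_1,\xi_2,\ldots\in\CH^4(\Xbar,1)\,,\qquad [-1]^*\xi_i=-\xi_i\,,$$
with linearly independent images under $\rho$. They are linearly independent modulo decomposable classes.

\vspace{6pt}
\noindent{\em Step 2.} We treat $\CH^3(A,1)$.

Let $h\in\CH^1(\CX)$ be the class of a symmetric line bundle which represents twice the polarization. The Pontryagin product and the intersection product define operators
$$\Lambda(\xi)=\xi * h^3\,,\qquad L(\xi)=h\cdot\xi\,,$$
which lower and raise the codimension by 1. Both are given by correspondences over $S$. They preserve decomposable classes and commute with $\partial$ and $[-1]^*$.

On the rational homology of $X_0$, the map $\Lambda:H_3\rightarrow H_5$ is the wedge product with a non-degenerate bivector, and $L:H_5\rightarrow H_3$ is the Lefschetz operator. Both are $\Sp_8$-equivariant isomorphisms. Hence, $L\Lambda$ acts on the irreducible quotient $V$ by a scalar $\kappa\in\BQ^*$. By the functoriality of the Abel-Jacobi map and property (d),
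$$\rho\circ L\circ\Lambda=\kappa\cdot\rho\,.$$
The map $\rho\circ L$ vanishes on decomposable classes. The classes
$$\Lambda\xi_i\in\CH^3(\Xbar,1)$$
are therefore linearly independent modulo decomposable classes.

\vspace{6pt}
\noindent{\em Step 3.} We consider the regulator.

Transport the classes $\xi_i$ and $\Lambda\xi_i$ to $A$ by Lemma \ref{fam}. They remain independent modulo decomposable classes, and $[-1]^*$ acts on them by $-1$. The regulator on $\CH^c(A,1)$ takes values in
$$H^{2c-1}_{\mathcal{D}}(A,\BQ(c))=H^{2c-2}(A,\BC)\,/\,\big(F^c+H^{2c-2}(A,\BQ(c))\big)\,,$$
on which $[-1]^*$ acts trivially. The regulators of all these classes therefore vanish. \qed

\end{document}
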